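# Moduli of isocrystals without lifts, and a Lefschetz formula for F-isocrystals of every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oh and Shimizu constructed moduli stacks of crystals and isocrystals on smooth proper varieties that lift to the Witt vectors, and used them to count F-isocrystals of rank one. We remove the lifting hypothesis. For every smooth projective variety over a finite field and every rank, we then construct a rigid analytic space of semisimple isocrystals and prove a Lefschetz trace formula for Frobenius pullback on it. As a consequence, the number of irreducible local systems fixed by the m-th power of Frobenius has the form $\sum n_j\alpha_j^m$. The same holds on open curves with prescribed finite local monodromy, tame or wild.

## 1. Introduction

Let $k=\mathbb F_q$ have characteristic $p$. Put $W=W(k)$ and $K=W[1/p]$, and let $\ell\ne p$ be a prime. Write $F$ for the $q$-Frobenius of a $k$-variety $Z$. Let $N_m(Z,r)$ be the number of isomorphism classes of irreducible rank $r$ isocrystals $E$ on $Z$, with coefficients in $\overline K$, such that $F^{m*}E\cong E$.

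### Previous results

Oh and Shimizu [OS, Theorems 1.1–1.3] prove the following when $Z$ has a smooth proper lift to $W$.

* Crystals form a formal algebraic stack and isocrystals form an adic stack. Both carry the endomorphism $V=F^*$.
* For a projective lift, the fixed points of $V$ on the irreducible locus are discrete.
* For curves and abelian varieties, this geometry computes $N_m(Z,1)$.

Deligne [De, 2.15] conjectured that on a curve, the number of irreducible local systems with prescribed tame ramification fixed by $F^m$ has the form $\sum n_j\alpha_j^m$, with $n_j\in\mathbb Z$ and Weil numbers $\alpha_j$. Automorphic methods prove this in the following cases:

* no ramification (Drinfeld [Dr] in rank two, Yu [Y1] in all ranks);
* tame ramification in rank two, for $p\neq2$ [Y2];
* certain unipotent or generic tame ramification (Deligne–Flicker, Flicker, Arinkin, Yu; see the introduction of [Y2]).

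Deligne [De, 2.18] also proposed a geometric explanation: a trace formula for $V$ on an open part of the $p$-adic de Rham moduli space. To my knowledge this has been carried out only in rank one [De, Ka, OS], and no general counting theorem in higher rank was known for $\dim Z>1$ or for wild ramification.

### New results

No lift of $Z$ is assumed below, and there is no restriction on $p$ or $r$.

**Theorem A.** *Let $Z$ be smooth and proper over $k$.*

1. *The stack $\mathcal M_{\rm cris}(Z)$ of crystals is a formal algebraic stack, locally formally of finite type over $W$, with affine diagonal.*
2. *The stack $\mathcal M_{\rm isoc}(Z)$ of isocrystals is an adic stack over $K$, and $\mathcal M_{\rm cris}(Z)_\eta\to\mathcal M_{\rm isoc}(Z)$ is an epimorphism.*

*Both stacks carry $V=F^*$. They are the stacks of [OS] when $Z$ lifts.*

**Theorem B.** *Let $Z$ be smooth, projective and geometrically connected, of positive dimension. For each $r$ there is a reduced, finite-dimensional, partially proper rigid space $M_r$ over $K$, with an endomorphism $V$, such that:*

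1. *$M_r(\overline K)$ is the set of semisimple rank $r$ isocrystals on $Z$. A family over a reduced rigid space $T$ induces a morphism $T\to M_r$, $t\mapsto E_t^{ss}$.*
2. *The reducible isocrystals form a Zariski closed, $V$-stable subspace $M_r^{\rm dec}$.*
3. *$V[E]=[(F^*E)^{ss}]$, and $V(M_r)$ lies in a quasi-compact open subset.*

For a rigid space $Y$, write $H^i(Y)=H^i(R\varprojlim_nR\Gamma(Y_{\mathbb C_p},\mathbb Z/\ell^n))[1/\ell]$.

**Theorem C.** *Let $Y\subset M_r$ be a reduced, Zariski closed, $V$-stable subspace, defined over a finite extension of $K$. Then $V^*$ has finite rank on $H^*(Y)$. For every $m\geq1$ the fixed locus $Y^{V^m}$ is finite étale, and*
$$\#Y^{V^m}(\overline K)=\sum_i(-1)^i\operatorname{Tr}(V^{*m}\mid H^i(Y)).$$
*In particular,*
$$N_m(Z,r)=\sum_i(-1)^i\Big(\operatorname{Tr}(V^{*m}\mid H^i(M_r))-\operatorname{Tr}(V^{*m}\mid H^i(M_r^{\rm dec}))\Big).$$
*There are finitely many integers $n_j$ and algebraic integers $\alpha_j$ with $N_m(Z,r)=\sum n_j\alpha_j^m$ for all $m\geq 1$.*

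**Corollary D.** *Each of the following functions of $m$ has the form $\sum n_j\alpha_j^m$, with $n_j\in\mathbb Z$ and algebraic integers $\alpha_j$.*

1. *The number of irreducible rank $r$ $\overline{\mathbb Q}_\ell$-local systems on $Z_{\bar k}$ fixed by $F^{m*}$, for $Z$ as in Theorem B.*
2. *The same number on a smooth geometrically connected curve, with prescribed local monodromy $\mathfrak R_s$ at each geometric puncture $s$. Here each $\mathfrak R_s$ has finite image, possibly wild, and $F^*\mathfrak R_{F(s)}\cong\mathfrak R_s$.*

Two of Deligne's predictions are not proved here: that the $\alpha_j$ are Weil numbers, and that for a curve $M_r$ has the cohomology of the whole de Rham moduli space. We also do not treat the logarithmic variant of [OS].

### Conventions

For a $W$-algebra $A$ in which $p$ is nilpotent, $\mathcal M(A)=\mathcal M_{\rm cris}(Z)(A)$ is the groupoid of $A$-flat finitely presented crystals on $Z_{A/p}/A$. Flatness is tested on smooth lifts of affine opens of $Z$. On such a lift, a crystal is a module with an integrable connection whose $p$-curvature modulo $p$ is nilpotent.

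Let $L/K$ be finite, with uniformizer $\pi$. An isocrystal over $L$ is an object of $\mathcal M(\operatorname{Spf}\mathcal O_L)$ up to isogeny, and a representative is a *lattice*. We pass to the limit over $L$, so finite extensions of $k$ do not change the category.

We use the following standard facts, valid on any smooth geometrically connected variety. Isocrystals form an abelian category, they are vector bundles on the generic fibres of local lifts, and pullback is exact. A subisocrystal is determined by its fibre at one point.

Rigid spaces are adic spaces locally of finite type. Images of quasi-compact morphisms are closed in the constructible topology, and classical points are dense in that topology [H1, §4]. This gives:

**(D)** *Let $g:U\to X$ be quasi-compact. If $g':T\to X$ sends every classical point into $g(U)$, then $g'(T)\subset g(U)$.*

## 2. The stack of crystals

In §§2–3, $Z$ is smooth and proper.

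**Lemma 2.1.** *For $E,E'\in\mathcal M(A)$ there is a perfect complex $P(E,E')$ over $A$, of Tor-amplitude $\geq0$ and compatible with base change, such that $\operatorname{Hom}(E,E'\otimes J)=H^0(P(E,E')\otimes^LJ)$ for all $A$-modules $J$.*

*For a square-zero extension of $A$ by $J$, there is a functorial obstruction to lifting $E$ in $H^2(P(E,E)\otimes^LJ)$. If it vanishes, the classes of lifts form a torsor under the corresponding $H^1$.*

*Proof.* Consider the site of $p$-completed PD-envelopes of affine opens of $Z$ in smooth affine formal $W$-schemes, with Zariski coverings and structure sheaf $\mathcal O\otimes_WA$. Crystals are the quasi-coherent modules on it. Each object is locally a completed PD-polynomial algebra over a smooth lift. So it is $W$-flat, and its morphisms to smooth lifts are flat modulo each $p^n$.

On a smooth lift, a finitely presented $A$-flat module has a finite projective resolution. Hence $E$, $E'$ and $G=R\mathcal Hom(E,E')$ are perfect complexes on this site. Put $P=R\Gamma(G)$.

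By the crystalline Poincaré lemma, $P$ is a finite Čech totalization of de Rham complexes. It therefore commutes with base change and with $\otimes^LJ$. Moreover, $P\otimes^LA/p$ has a finite filtration with perfect graded pieces $R\Gamma(Z_{A/p},G\otimes\Omega^j)[-j]$. Since $p$ is nilpotent, $P$ is perfect.

We have $H^i(P\otimes^LJ)=\operatorname{Ext}^i(E,E'\otimes J)$, which vanishes for $i<0$. The last assertion is the deformation theory of flat modules on a ringed topos [Il, IV.3.1]. ∎

Thus the Hom functor is the kernel of a map of vector bundles on $\operatorname{Spec}A$. It follows that the diagonal of $\mathcal M$ is affine and finitely presented.

Flat descent shows that $\mathcal M$ is a stack. Patching of flat modules shows that it is *homogeneous*:
$$\mathcal M(B\times_AA')=\mathcal M(B)\times_{\mathcal M(A)}\mathcal M(A')$$
whenever $A'\to A$ is surjective with nilpotent kernel.

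**Proof of Theorem A(1).** The results of [OS, §§5.1–5.2] use no lift. They show that the stack $\mathcal M_{\rm dR}(Z/k)$ of integrable connections is algebraic and locally of finite type. They also show that $\mathcal M\otimes k$ is its completion along a reduced closed substack $\mathcal N$.

Let $\mathcal I$ be the ideal of $\mathcal N$ in $\mathcal M$. Its pullback to any affine scheme is finitely generated and nilpotent. So $\mathcal M$ is the union of the closed substacks $\mathcal M_n=V(\mathcal I^n)$.

Suppose that $x:\operatorname{Spec}B\to\mathcal M_n$ is smooth, with $B$ of finite type over $W$. We extend $x$ to a smooth chart of $\mathcal M_{2n}$, using extension functors as in [Ha].

Let $\operatorname{Ex}(J)$ be the set of classes of pairs $(B',x')$, where $B'$ is a square-zero extension of $B$ by $J$ and $x'\in\mathcal M(B')$ lifts $x$. Homogeneity makes $\operatorname{Ex}$ a half-exact $B$-linear functor. With $P=P(x,x)$, there is an exact sequence
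$$\operatorname{Der}_W(B,J)\to H^1(P\otimes^LJ)\to\operatorname{Ex}(J)\to\operatorname{Exal}_W(B,J)\to H^2(P\otimes^LJ).$$
The four outer terms commute with products, so $\operatorname{Ex}$ does too. Smoothness of $x$ gives:

$(*)$ An extension $(B',x')$ with $\mathcal I^nB'=0$ is trivial.

If an extension becomes trivial after pushout along an injection of modules, then $\mathcal I^nB'=0$. By $(*)$, the functor $\operatorname{Ex}$ is therefore left exact. A left exact functor on modules that preserves products is representable (Watts' theorem), so $\operatorname{Ex}=\operatorname{Hom}_B(J_0,-)$.

Let $(B',x')$ be the universal extension. By $(*)$, its pushout to $J_0/\mathcal I^nB'$ is trivial. Hence $J_0=\mathcal I^nB'$. In particular $B'$ is of finite type, $B'/\mathcal I^nB'=B$, and $x'$ lands in $\mathcal M_{2n}$.

We claim that $x':\operatorname{Spec}B'\to\mathcal M_{2n}$ is smooth. It is representable and finitely presented because the diagonal is. By homogeneity, formal smoothness amounts to splitting each square-zero extension $(B'',x'')$ of $(B',x')$ with $\mathcal I^{2n}B''=0$.

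By $(*)$, the map $B''/\mathcal I^nB''\to B$ splits compatibly with the objects. Pulling $B''$ back along this splitting gives an extension of $(B,x)$ by $\mathcal I^nB''$. Universality then gives a map $(B',x')\to(B'',x'')$. Its composite with the projection is an endomorphism of the universal extension, so it is the identity on $B$ and on $J_0$. It is therefore invertible, which proves the claim.

Start with a smooth affine chart of $\mathcal N$ and iterate. We obtain rings $B_n$ for $n=1,2,4,\dots$, with $B_{2n}/\mathcal I^nB_{2n}=B_n$. Their limit $\widehat B$ is a Noetherian adic ring, formally of finite type over $W$. The map $\operatorname{Spf}\widehat B\to\mathcal M$ is representable and smooth, and these charts cover $\mathcal M$. ∎

## 3. The stack of isocrystals

A *model* of a $K$-affinoid algebra $A$ is an open $W$-subalgebra $A_0$, topologically of finite type. Take the objects of $\mathcal M(\operatorname{Spf}A_0)$, let the model grow, and invert $p$ on morphisms. We define $\mathcal M_{\rm isoc}$ to be the étale stackification of the resulting groupoids. Its objects are *families of isocrystals*.

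**Proof of Theorem A(2).** Passing to the limit in Lemma 2.1 gives a perfect complex $P(E,E')$ over $A_0$. Over any affinoid $A$-algebra $A'$, the module of morphisms is $H^0(P(E,E')\otimes^LA')$. So the Isom functors are represented by rigid spaces.

Let $\mathcal U$ be the disjoint union of the generic fibres of the charts of §2. Smooth surjections have sections étale locally, so $\mathcal U\to\mathcal M_{\rm isoc}$ is an epimorphism. Hence $\mathcal M_{\rm isoc}=[\mathcal U/\mathcal R]$, where $\mathcal R$ is the Isom space over $\mathcal U\times\mathcal U$. We show that the projections $\mathcal R\to\mathcal U$ are smooth by the infinitesimal criterion.

Let $A'\to A$ be a surjection of finite local $K$-algebras with square-zero kernel $J$. Let $u\in\mathcal U(A)$, let $E'$ come from $\mathcal U(A')$, and fix an isogeny between $E_u$ and the restriction of $E'$. Choose a surjection of models $A_0'\to A_0$ over which these data are defined, and let $J_0$ be its kernel. We have an exact sequence
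$$0\to E_u\otimes_{A_0}J\to E'[1/p]\to E_u[1/p]\to0 .$$

Let $G$ be the intersection of $p^{-b}E'$ with the preimage of $E_u$. For large $b$, the map $G\to E_u$ is onto. Its kernel is coherent, so it lies in $E_u\otimes p^{-c}J_0$ for large $c$. Put
$$A_0''=A_0'+p^{-c}J_0,\qquad E''=G+E_u\otimes p^{-c}J_0.$$
Then $E''$ is a crystal over the model $A_0''$, isogenous to $E'$. It is an extension of $E_u$ by $E_u\otimes p^{-c}J_0$, so it is flat by the local criterion. Since the chart is smooth over $\mathcal M$, the point $u$ lifts to an $A_0''$-point inducing $E''$. This proves smoothness.

A smooth groupoid in rigid spaces defines an adic stack [OS, §3.4], and the epimorphism $\mathcal U\to\mathcal M_{\rm isoc}$ factors through $\mathcal M_\eta$. Since $F$ is flat, $F^*$ acts on both stacks. For liftable $Z$, the moduli descriptions in [OS, §7] give the same functor $\mathcal M$ and the same groupoid $\mathcal R\rightrightarrows\mathcal U$. ∎

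## 4. Lattices, p-curvature and curves

From now on $Z$ is as in Theorem B, with a fixed projective embedding.

### Bounded lattices

Bhatt [Bh, Theorem 5.6 and its corollary] proves that the crystalline Chern classes of a $p$-torsion-free coherent crystal vanish. For a lattice $E$, the class of $E/p$ in $K$-theory is a multiple of that of $E/\pi$. Hence $E/\pi$ has Hilbert polynomial $\operatorname{rk}(E)\,\chi(\mathcal O_Z(n))$.

**Lemma 4.1.** *Every isocrystal has a lattice $E$ such that $E/\pi$ is torsion-free and slope semistable as a connection.*

*Proof.* This is Langton's argument; compare [HL, Theorem 2.B.1] and, for crystals, [ES].

Start with a reflexive lattice $E_0$, so that $E_0/\pi$ is torsion-free. If $E_n/\pi$ is unstable, let $D_n$ be its maximal destabilizing subconnection and $G_n$ the quotient. Put $E_{n+1}=\ker(E_n\to G_n)$. There is an exact sequence
$$0\to G_n\to E_{n+1}/\pi\to D_n\to0.$$

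Suppose the process never stops. If $D_{n+1}\cap G_n\neq0$, then $0<\mu(D_{n+1})<\mu(D_n)$. Otherwise $D_{n+1}\hookrightarrow D_n$ and $G_n\hookrightarrow G_{n+1}$. So eventually only the second case occurs, with constant ranks and degrees. The $G_n$ then increase inside a common double dual, and so they stabilize.

After renumbering, multiplication by $\pi$ gives isomorphisms $E_n/E_{n+1}\to E_{n+1}/E_{n+2}$ for all $n$. Then the $E_0/E_n$ are compatible flat crystals over $\mathcal O_L/\pi^n$. They define a lattice whose reduction $G_0$ has negative degree. This contradicts Bhatt's theorem. ∎

The sheaves underlying these semistable connections of rank $r$ have bounded $\mu_{\max}$, by the argument of [S1, Lemma 3.3]. They therefore form a bounded family [L1]. The forgetful map from connections to sheaves is of finite type [OS, §5.1].

Hence there is a quasi-compact open $\mathcal M^b\subset\mathcal M$, with torsion-free fibres of rank $r$, that contains a lattice of every rank $r$ isocrystal. For a curve we take $\mathcal M^b$ to be the semistable locus of degree zero.

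### A height function

Fix a lift of an affine open of $Z$ with étale coordinates, and let $\partial_i$ be the coordinate derivations. A lattice $E$ of rank $r$ is free at the generic point of the special fibre, where the local ring is a discrete valuation ring with uniformizer $\pi$.

For indeterminates $\xi_i$, apply
$$\Theta=\sum_i\xi_i\nabla(\partial_i)^p$$
to a basis. Let $a_1,\dots,a_r$ be the coefficients of the characteristic polynomial of the resulting matrix. Using Gauss norms, put
$$h(E)=\max(|p|,\|a_1\|,\dots,\|a_r\|).$$

**Lemma 4.2.**

1. *The $a_j\bmod p$, and hence $h(E)$, depend only on the semisimplified isocrystal.*
2. *$h(F^*E)=|p|$.*
3. *On a family with quasi-compact base, $\sup h<1$.*
4. *For each $\epsilon<1$ there is a family over a quasi-compact space $U_\epsilon$, with lattices in $\mathcal M^b$, containing every rank $r$ isocrystal with $h\le\epsilon$.*
5. *There is a smooth curve $C\subset Z$, cut out by $\dim Z-1$ hypersurfaces of degrees $\geq3$, with $h(E|_C)=h(E)$ for all $E$ of rank $r$.*

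*Proof.* (1) Modulo $p$, the operator $\Theta$ is the $p$-curvature, which is linear. So $a_j\bmod p$ is independent of the basis. By elementary divisors, two lattices have bases of the form $(e_i)$ and $(\pi^{n_i}e_i)$. Since $\Theta$ is $L$-linear, the two matrices are conjugate. Finally, characteristic polynomials are multiplicative in exact sequences.

(2) A Frobenius pullback has zero $p$-curvature modulo $p$.

(3) We may assume that the family is defined over a model. Then $\Theta^N\equiv0\pmod p$ for some $N$, so $h\le|p|^{1/N}$ on every fibre.

(4) Put $\mathbb H_j(Z)=H^0(Z,\operatorname{Sym}^j\mathrm{Fr}^*\Omega^1_Z)$, where $\mathrm{Fr}$ is the absolute Frobenius. A flat family of torsion-free connections over a $k$-algebra $A$ is locally free outside fibrewise codimension two. The coefficients $a_j$ of its $p$-curvature therefore extend to elements of $\mathbb H_j(Z)\otimes A$.

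Their coordinates cut out the nilpotent locus set-theoretically. So on a chart of $\mathcal M^b$, lifts of these coordinates together with $p$ generate an ideal of definition. At a classical point, $h$ is the maximum of the absolute values of these generators. For $\epsilon\in p^{\mathbb Q}$ with $|p|\le\epsilon<1$, the locus where they are all at most $\epsilon$ is affinoid. Take the union over finitely many charts.

(5) A lattice with torsion-free reduction is free at the generic point of any divisor. By (1) and functoriality of $p$-curvature, the sections $a_j$ commute with restriction to a smooth connected divisor. By induction they commute with restriction to successive smooth hypersurface sections.

It now suffices to make $\mathbb H_j(Z)\to\mathbb H_j(C)$ injective for $j\le r$. These finite-dimensional spaces are detected by finitely many tangent vectors at distinct closed points. Poonen's Bertini theorem with Taylor conditions [Po, Theorem 1.2] gives successive smooth sections of large degree containing these tangent vectors. ∎

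### A Lefschetz theorem

Abe and Esnault [AE] prove a Lefschetz theorem for overconvergent F-isocrystals. We need one with no Frobenius structure and no convergence hypothesis.

**Lemma 4.3.** *Let $C\subset Z$ be a smooth complete intersection curve, cut out by hypersurfaces of degrees $\geq3$. For an isocrystal $E$ on $Z$, every subisocrystal $E'\subset E|_C$ extends to a subisocrystal of $E$. Hence restriction to $C$ is fully faithful and preserves irreducibility.*

*Proof.* We extend $k$ freely. Fix $x\in C(k)$. Let $S$ be the space of tuples of equations of the given degrees that vanish at $x$ and cut out a smooth curve. It is open in an affine space. Let $\Gamma\to S$ be the universal curve, $e:\Gamma\to Z$ the evaluation map, $\sigma$ the section given by $x$, and $s\in S$ the point giving $C$.

*Step 1: $E'$ extends to a subisocrystal $G\subset e^*E$.* The affine opens containing $s$ cover $S$, and extensions are unique. So we may work over one such open.

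Pointed curves are unobstructed, so the family and its section lift over a smooth formal lift of this open. Pass to generic fibres. The base is $\operatorname{Sp}A$ with $A$ a regular domain, and $\sigma^*e^*E$ is the constant connection $E_x\otimes A$.

Consider the functor of subbundles of $e^*E$ that are stable under the relative connection and equal to $E'_x$ along $\sigma$. Such subbundles have degree zero, so the functor is a closed subscheme $T$ of a Quot scheme. A horizontal subbundle is determined by its restriction to $\sigma$. Thus $T\to\operatorname{Spec}A$ is a proper monomorphism, that is, a closed immersion.

Let $\tilde s$ be a classical point lifting $s$. In characteristic zero, restriction identifies integrable connections on the formal neighbourhood of the fibre over $\tilde s$ with connections on that fibre. So $E'$ extends horizontally to the formal neighbourhood, and this extension is constant along $\sigma$.

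Hence $T$ contains every infinitesimal neighbourhood of $\tilde s$, and $T=\operatorname{Spec}A$. The resulting subbundle is horizontal in all directions, since this holds on the formal neighbourhood. It defines $G$.

*Step 2: descent to $Z$.* Over $Z\setminus\{x\}$, the space $\Gamma$ is open in a vector bundle, and $e$ is surjective by Bertini's theorem. So $Z\setminus\{x\}$ is covered by opens on which $e$ has a section $\tau$.

On the preimage of such an open, which is geometrically irreducible, the subisocrystals $e^*\tau^*G$ and $G$ agree along $\tau$. They are therefore equal. So the $\tau^*G$ glue to a subisocrystal on $Z\setminus\{x\}$ that restricts to $E'$ on $C\setminus\{x\}$. Repeat the construction with a second point of $C$, and glue by uniqueness.

Full faithfulness follows by extending graphs of morphisms. ∎

## 5. The space of semisimple isocrystals

### A criterion for closed images

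The next lemma is a non-archimedean analogue of Kuhlmann's semi-proper mapping theorem.

**Lemma 5.1.** *Let $g:U\to D=\operatorname{Sp}A$ be a morphism of rigid spaces over a finite extension of $\mathbb Q_p$, with $U$ quasi-compact. If $g(U)$ is stable under specialization in the adic space $D$, then it is Zariski closed.*

*Proof.* We may assume that $U$ is reduced and affinoid. Let $B\subset\mathcal O(U)$ be the closed subalgebra of functions that are constant on the fibres of $U(\overline K)\to D(\overline K)$. We first show that $B$ is finite over $A$.

The hypothesis survives finite extension of the base field. By the reduced fibre theorem [BLR], we may therefore assume that $\mathcal O(U)^\circ/\pi$ is reduced and of finite type. It contains $B^\circ/\pi$.

Fix a model $A_0$ of $A$ and an element $b\in B^\circ$. Let $\kappa$ be the residue field at a generic point of $\mathcal O(U)^\circ/\pi$, and let $u\in U$ be the corresponding rank one point. Let $O\subset\kappa$ be a valuation ring containing the image of $A_0$. It determines a valuation subring of the completed residue field of $u$, and a specialization $y'$ of $g(u)$ in $D$.

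By hypothesis, $y'=g(u')$ for some $u'$. Amalgamate these two valued fields over that of $y'$, obtaining an affinoid field $(\Omega,\Omega^+)$. The function $b\otimes1-1\otimes b$ is nilpotent on $U\times_DU$, so $b(u)=b(u')\in\Omega^+$. Hence the image of $b$ in $\kappa$ lies in $O$.

As $O$ was arbitrary, $B^\circ/\pi$ embeds in the product of the integral closures of $A_0/\pi$ in finitely many finitely generated fields. This product is a finite $A_0$-module. By completeness, $B$ is finite over $A$.

Now let $y$ be a classical point of the Zariski closure of $g(U)$, and let $t\in\mathfrak m_y$. We claim that $y$ lies in the Zariski closure of $g(U)\cap\{t=0\}$.

Suppose that $c\in A$ vanishes on that set. Then $c^n=te$ in $\mathcal O(U)$ for some $n$ and $e$. The function $ce$ equals $c^{n+1}/t$ where $t\neq0$ and vanishes elsewhere, so $ce\in B$. Choose a prime of $B$ over $\mathfrak m_y$. It contains $t\cdot ce=c^{n+1}$, so $c(y)=0$. This proves the claim.

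Replace $U$ by $g^{-1}\{t=0\}$ and repeat with generators of $\mathfrak m_y$. We find that $g^{-1}(y)$ is nonempty. Thus $g(U)$ contains all classical points of its Zariski closure, and (D) finishes the proof. ∎

### Specialization

Let $C$ be a smooth projective geometrically connected curve, with a chosen lift to $W$. The stack of semistable connections of rank $r$ and degree zero on the lift has the form $[Q/G]$, with a quasi-projective GIT quotient $\mathbf M_C$ over $W$ [S1; L2, Theorem 1.1]. The map $[Q/G]\to\mathbf M_C$ is surjective and universally closed [Al, Theorem 5.3.1]. It identifies two geometric points exactly when they have the same Jordan–Hölder factors.

In characteristic zero every connection is semistable of degree zero. So $X_C=(\mathbf M_{C,K})^{an}$ parametrizes all semisimple connections of rank $r$. It is normal by [S2, Theorem 11.1]; in genus at most one it is a point or a symmetric power of a smooth surface.

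Take any morphisms $C_0,\dots,C_n\to Z$ from such curves. A family of rank $r$ isocrystals on $Z$ over $T$ is locally free on the generic fibres of local lifts, by the fibrewise criterion. Pulling it back to the curves gives a morphism
$$g:T\to\mathbf X=\prod_iX_{C_i}.$$
Let $\Sigma\subset\mathbf X$ be the union of the images of all these morphisms. It is the image of the rank $r$ part of the atlas $\mathcal U$.

**Lemma 5.2.** *$\Sigma$ is stable under specialization.*

*Proof.* First let $O$ be a valuation ring of a field $\kappa\supset k$. Every $E\in\mathcal M(\kappa)$ extends to $O$, as follows. Choose an $\mathcal O_{Z_O}$-submodule of finite type that generates $E$, and take the subconnection it generates. This is of finite type, because the operators $\nabla(\partial_i)$ commute and are nilpotent. It is $O$-torsion-free, hence flat, hence finitely presented [St, Tag 053E].

A specialization of a point of $\Sigma$ is described by the following data:

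* a chart $\operatorname{Spf}B$;
* a point $u:B\to\mathcal O_\Omega$, with $\Omega$ complete and algebraically closed;
* a valuation ring $O$ of the residue field $\kappa$ of $\Omega$, with preimage $\Omega^+\subset\mathcal O_\Omega$.

Extend the reduction of $E_u$ from $\kappa$ to $O$. Since $O$ is strictly henselian, this extension comes from a map $B'\to O$ for some chart $\operatorname{Spf}B'$. By smoothness of that chart, $B'\to\kappa$ lifts to a map $u':B'\to\mathcal O_\Omega$ with $E_{u'}\cong E_u$.

The map $u'$ takes values in $\Omega^+$, so it defines $\operatorname{Spa}(\Omega,\Omega^+)\to\mathcal U$. On $\operatorname{Spa}(\Omega,\mathcal O_\Omega)$ we have $gu'=gu$. Since $\mathbf X$ is separated, $gu'$ sends the closed point to the given specialization. ∎

### Curves

The nilpotent locus $Q^{nil}\subset Q_k$ is closed, and nilpotence depends only on Jordan–Hölder factors. So $Q^{nil}$ is the preimage of a closed subset $\mathbf N\subset\mathbf M_{C,k}$. Let $M_C\subset X_C$ be the tube of $\mathbf N$, an open subspace.

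**Proposition 5.3.**

1. *Suppose $T\to X_C$ sends all classical points to isocrystals with $h\le\epsilon<1$. Then its image lies in a quasi-compact open of $M_C$.*
2. *A family of connections whose classifying map lands in $M_C$ is a family of isocrystals.*
3. *$M_C$ is partially proper, and $\sup h<1$ on each quasi-compact open of $M_C$.*
4. *The map $[E]\mapsto[(F^*E)^{ss}]$ is a morphism $V:M_C\to M_C$, with image in a quasi-compact open.*

*Proof.* (1) The space $U_\epsilon$ of Lemma 4.2(4) maps into $M_C$, because its lattices are semistable and nilpotent. Apply (D).

(2) Isocrystals form an open substack of the analytic stack of connections [OS, §7.2]. So it suffices to treat a point over $\operatorname{Spa}(\Omega,\Omega^+)$ with $\Omega$ algebraically closed.

Its image in $\mathbf M_C(\Omega)$ extends to $\Omega^+$. By universal closedness, a $G$-translate of a representative in $Q(\Omega)$ is integral over some extension of the valued field $(\Omega,\Omega^+)$. Algebraically closed nontrivially valued fields are existentially closed (A. Robinson), so such a translate already exists in $Q(\Omega^+)$. It lies in the tube of $Q^{nil}$, where the universal connection is a family of isocrystals.

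(3) The map $Q_K\to\mathbf M_{C,K}$ is universally submersive. By [Vo, Theorem 3.1.9], there is a proper surjection $\mathbf M'\to\mathbf M_{C,K}$, with $\mathbf M'$ reduced, that lifts Zariski locally to $Q_K$. Let $M'$ be the preimage of $M_C$ in its analytification.

By (2), $M'$ locally carries families of isocrystals. The bound on $h$ now follows from Lemma 4.2(3). Together with (1), this also shows that $M_C=\Sigma$ for $Z=C_0=C$ and $n=0$. By Lemma 5.2, $M_C$ is stable under specialization in the partially proper space $X_C$. So it is partially proper.

(4) Apply $F^*$ to the local families on $M'$. Since $F^*$ is exact, the resulting maps agree on classical points. They therefore glue to $v:M'\to M_C$, which is constant on the fibres of $M'(\overline K)\to M_C(\overline K)$.

The map $M'\to M_C\times M_C$ given by the projection and $v$ is proper. Its reduced image is proper over the first factor and bijective on $\overline K$-points. In characteristic zero, a proper bijection from a reduced space to a normal space is an isomorphism. So the image is the graph of a morphism $V$. The last assertion follows from (1) and Lemma 4.2(2). ∎

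### The general case

**Proposition 5.4.** *Let $C_0=C\subset Z$ be as in Lemma 4.2(5), and let $C_1,\dots,C_n\to Z$ be arbitrary. Then $\Sigma$ is a Zariski closed subset of $M_C\times\prod_{i\geq1}X_{C_i}$.*

*Proof.* It lies in this space by Lemma 4.2(3),(5) and Proposition 5.3(1).

Let $D$ be an affinoid open of this space. By Proposition 5.3(3) and Lemma 4.2(5), there is an $\epsilon<1$ such that every isocrystal on $Z$ mapping into $D$ has $h\le\epsilon$. By (D), the set $\Sigma\cap D$ is the image of the quasi-compact space $U_\epsilon\times_{\mathbf X}D$. Lemmas 5.2 and 5.1 show that it is Zariski closed in $D$. ∎

**Proof of Theorem B.** Take $n=0$, and let $M_r=\Sigma\subset M_C$ with its reduced structure. By Lemma 4.3, its $\overline K$-points are the semisimple rank $r$ isocrystals on $Z$. By the same lemma, $M_r^{\rm dec}$ is its intersection with the Zariski closed reducible locus of $X_C$.

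The functor $F^*$ is exact and commutes with restriction, so $V$ preserves $M_r$ and $M_r^{\rm dec}$. The remaining assertions follow from Proposition 5.3. ∎

## 6. A fixed point formula

The spaces $M_r$ can be singular and are usually not proper, so we need a formula suited to them. The proof below follows Dold's construction of the fixed point index in topology. The homotopy in its last step is in the spirit of Varshavsky's computation of transversal local terms [Va].

Call a germ *conical* if it is isomorphic to the germ at the vertex of the spectrum of a finitely generated, positively graded algebra.

**Theorem 6.1.** *Let $Y$ be a partially proper rigid space of finite dimension over $\mathbb C_p$. Let $f:Y\to Y$ have image in a quasi-compact open $U$. Suppose that at each classical fixed point $y$, the germ $(Y,y)$ is conical and $1$ is not an eigenvalue of $df_y$ on the Zariski tangent space. Then the fixed locus is finite and reduced, and*
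$$\#\operatorname{Fix}(f)=\sum_i(-1)^i\operatorname{Tr}(f^*\mid H^i(U,\mathbb Q_\ell)).$$

*Proof.* The fixed locus is Zariski closed in $U$ and has zero tangent spaces. So it is finite and reduced.

Put $\Lambda=\mathbb Z/\ell^n$. We use compact supports, base change and duality from [H2, Chapters 5 and 7]. The complex $P=R\Gamma(U,\Lambda)$ is perfect, because $U$ has finite cohomology groups [Be] and finite cohomological dimension. It suffices to prove the formula in $\Lambda$ for every $n$.

Let $\omega$ be the dualizing complex of $Y$. Put $P_c=R\Gamma_c(Y,\omega)$, and let $\int:P_c\to\Lambda$ be the trace. Let $p_1,p_2$ be the projections of $Y\times Y$.

*Step 1: the natural map $p_2^*\omega\to p_1^!\Lambda$ is an isomorphism.* More generally, consider
$$p_2^*R\mathcal Hom(\mathcal F,\omega)\to R\mathcal Hom(p_2^*\mathcal F,p_1^!\Lambda).$$
Suppose $\mathcal F=Rb_*\Lambda$, with $b$ proper and with smooth source. Then this map is an isomorphism by proper base change and Poincaré duality.

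Locally on $Y$, such complexes generate a triangulated category containing $\Lambda$. Indeed, take a resolution of singularities, use the Mayer–Vietoris triangle for the singular locus and its preimage, and induct on the dimension. This proves Step 1.

The element $1\in H^0(Y,\Delta^!p_1^!\Lambda)$ now defines a diagonal class
$$\delta\in H^0_\Delta(Y\times Y,p_2^*\omega),$$
whose integral along $p_1$ is $1$. Define the local indices by
$$(f,\mathrm{id})^*\delta=(\operatorname{ind}_yf)_y\in H^0_{\operatorname{Fix}(f)}(Y,\omega)=\bigoplus_y\Lambda.$$

*Step 2: $\operatorname{Tr}(f^*\mid P)=\sum_y\operatorname{ind}_yf$.* Since $U$ is quasi-compact and $Y$ is partially proper, base change gives
$$P\otimes^LP_c=R\Gamma(U,Rp_{1!}p_2^*\omega)=\varinjlim_\Xi R\Gamma_{p_2^{-1}\Xi}(U\times Y,p_2^*\omega).$$
Here $\Xi$ runs through the quasi-compact closed subsets of $Y$. The diagonal in $U\times Y$ lies in $p_2^{-1}(\overline U)$, and $\overline U$ is quasi-compact. So $\delta$ gives a map $\Lambda\to P\otimes^LP_c$.

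Pullback along $(f,\mathrm{id}):Y\to U\times Y$ respects these supports. Followed by $\int$, it gives the pairing
$$\beta:P\otimes^LP_c\to\Lambda,\qquad a\otimes b\mapsto\int f^*a\cup b.$$
Thus $\beta\circ\delta=\sum_y\operatorname{ind}_yf$.

On the other hand, consider the composite
$$P\xrightarrow{\delta\otimes1}P\otimes^LP_c\otimes^LP\to P,$$
where the second map applies $\beta$ to the last two factors. It sends $a$ to $p_{1!}(\delta\cup p_2^*f^*a)$. Since $\delta$ comes from the diagonal, we may replace $p_2^*$ by $p_1^*$. So the composite is $f^*$ on $P$. As $P$ is perfect, the trace of such a composite is $\beta\circ\delta$.

*Step 3: $\operatorname{ind}_yf=1$.* Step 2, applied to the constant map with value $y$, shows that this constant map has index $1$.

Choose homogeneous coordinates $z_i$ at $y$, of weights $w_i>0$. For $|t|\le1$ put $c_t(z)=(t^{w_i}z_i)$. The maps $f_t=c_t\circ f$ are defined on a common neighbourhood $Y'$ of $y$. We have $f_1=f$, and $f_0$ is constant.

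The polynomial $\det(1-(df_t)_y)$ is nonzero at $t=0$ and at $t=1$. Let $T$ be the closed unit disc with the zeros of this polynomial removed. It is smooth and connected.

By Nakayama's lemma, the functions $f_t^*z_i-z_i$ generate the ideal $(z_i)$ near $\{y\}\times T$. So $\{y\}\times T$ is open and closed in the locus $f_t(z)=z$. Pull $\delta$ back along $(z,t)\mapsto(f_t(z),z)$ and keep this component of the support. We obtain a class in
$$H^0_{\{y\}\times T}(Y'\times T,\mathrm{pr}^*\omega)=H^0(T,\Lambda)=\Lambda,$$
where the first equality holds because $\mathrm{pr}:Y'\times T\to Y'$ is smooth. Its value at $t$ is $\operatorname{ind}_yf_t$. Hence $\operatorname{ind}_yf=\operatorname{ind}_yf_0=1$. ∎

## 7. Counting

Fix an isomorphism $\iota:\overline K\cong\mathbb C$. We use two theorems about a smooth projective curve over a finite field, both recalled in [OS, §6.4].

* An irreducible F-isocrystal is pure of weight $0$ after a constant twist [Ab].
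* The $H^1$ of an F-isocrystal that is pure of weight $0$ is pure of weight $1$ [K1].

Oh and Shimizu use these at irreducible fixed points. The next lemma covers all fixed points.

**Lemma 7.1.** *Let $y\in M_C(\overline K)$ be fixed by $V^m$. Every eigenvalue $\alpha$ of $V^m$ on the cotangent space at $y$ satisfies $|\iota\alpha|=q^{mw/2}$ for some integer $w\geq1$.*

*Proof.* Write $y=[E]$ with $E$ semisimple. Since $(F^{m*}E)^{ss}\cong E$, a count of lengths shows that $F^{m*}$ permutes the classes of simple summands of $E$. We may replace $m$ by a multiple, so that it fixes each of them. Choose $\varphi:F^{m*}E\cong E$ pure of weight $0$.

Let $R$ be the miniversal deformation ring of the connection $E$, over a large finite extension of $K$. It is the completed local ring of a Luna slice. By the slice theorem, $\widehat{\mathcal O}_{M_C,y}$ is the subring of $\operatorname{Aut}(E)$-invariants of $R$ (see [S2, §10]). This subring is reduced, so it embeds in $R_{\rm red}$.

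By Proposition 5.3(2), the universal connection on the slice is a family of isocrystals near $E$. Its pullback by $F^m$, together with $\varphi$, is again a deformation of $E$. It is therefore induced by an endomorphism $\widetilde V$ of $R$.

The tangent map of $\widetilde V$ is Frobenius on $\operatorname{Ext}^1(E,E)=H^1(C,\mathcal End\,E)$, which is pure of weight $1$. On $R_{\rm red}$, the map $\widetilde V$ extends the action of $V^m$ on $\widehat{\mathcal O}_{M_C,y}$.

Let $\mathfrak n$ be the maximal ideal of $R_{\rm red}$. By Chevalley's lemma, $\mathfrak n^N\cap\widehat{\mathcal O}_{M_C,y}\subset\mathfrak m_y^2$ for large $N$. So $\mathfrak m_y/\mathfrak m_y^2$ is an equivariant subquotient of $\mathfrak n/\mathfrak n^N$. Its eigenvalues are thus nonempty products of numbers of weight $1$. ∎

**Proof of Theorem C.** Choose a quasi-compact open $U\subset Y$ containing $V(Y)$. Then $V^*$ factors through the finite-dimensional space $H^*(U)$. So it has finite rank, and its positive powers have the same traces on $H^i(Y)$ and on $H^i(U)$.

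Let $y\in Y(\overline K)$ be fixed by $V^m$. The cotangent space of $Y$ at $y$ is a quotient of that of $M_C$. By Lemma 7.1, all eigenvalues of $V^m$ on it have positive integral weight, so none equals $1$. The fixed locus is quasi-compact, hence finite étale.

It remains to check that $(Y,y)$ is conical. Put $A=\widehat{\mathcal O}_{Y_{\mathbb C_p},y}$. Decompose each $A/\mathfrak m^n$ into generalized eigenspaces of $V^m$, and group them by weight. This gives compatible algebra gradings, in which $\mathfrak m^n/\mathfrak m^{n+1}$ has weights at least $n$.

Hence $A=\prod_{w\geq0}A_w$, with $A_0=\mathbb C_p$. The algebra $\bigoplus A_w$ is generated by homogeneous lifts of a basis of $\mathfrak m/\mathfrak m^2$. So the germ is formally conical. In characteristic zero, formally isomorphic analytic germs are isomorphic, by Artin approximation [Ar]. Theorem 6.1 now gives the trace formula.

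The fixed points of $V^m$ in $M_r\setminus M_r^{\rm dec}$ are exactly the objects counted by $N_m(Z,r)$. This gives the second formula, and an expression $N_m(Z,r)=\sum n_j\alpha_j^m$ with nonzero integers $n_j$ and distinct $\alpha_j\in\overline{\mathbb Q}_\ell^\times$.

Finally,
$$\exp\sum_mN_m(Z,r)\frac{t^m}{m}=\prod_{o}(1-t^{|o|})^{-1}\in1+t\mathbb Z[[t]],$$
where $o$ runs over the periodic orbits of irreducible isocrystals. This series is rational over $\overline{\mathbb Q}_\ell$, hence over $\mathbb Q$. By Fatou's lemma, the $\alpha_j$ are algebraic integers. ∎

**Proof of Corollary D.** Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\overline K$. We use the companion theorem ([Ab, AE, K2], building on L. Lafforgue and Drinfeld). On a smooth projective variety over a finite field, it matches irreducible $\ell$-adic sheaves and irreducible F-isocrystals with finite-order determinant, preserving Frobenius characteristic polynomials.

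Call a semisimple geometric local system, or a semisimple isocrystal, *periodic* if a power of $F^*$ fixes it. Over a finite extension of $k$, such an object underlies a sum of irreducible objects with finite-order determinant, and these are pure of weight $0$.

For two objects that are pure of weight $0$, the dimension of the geometric Hom space is the number of reciprocal poles of weight $2\dim Z$ of the $L$-function of their internal Hom. So companions preserve this dimension. They therefore induce a bijection between periodic objects on the two sides. It preserves rank and irreducibility, and it commutes with semisimplified pullback, in particular with $F^*$. Part (1) now follows from Theorem C.

For (2), let $X^\circ$ be the curve and $X$ its smooth compactification. Let $\mathcal P$ be the set of periodic irreducible rank $r$ local systems with the given local monodromy. We may assume that $\mathcal P$ has an element $\mathcal L$.

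The congruence subgroup of level $\ell^2$ is torsion-free. So a cover that trivializes a lattice of $\mathcal L$ modulo $\ell^2$ kills every $\mathfrak R_s$. Dominate such a cover by a Galois cover $X'\to X$ over $k$, étale over $X^\circ$, with group $G$.

The Godeaux–Serre construction, with Poonen's Bertini theorem, gives a smooth complete intersection surface $S$ over $k$ with a free $G$-action. Put
$$Z=(X'\times S)/G.$$
This variety is smooth, projective and geometrically connected. No lift of it is needed.

Since $S_{\bar k}$ is simply connected, local systems on $Z_{\bar k}$ are the same as $G$-equivariant local systems on $X'_{\bar k}$. These in turn are the local systems on $X^\circ_{\bar k}$ that become unramified on $X'$. Both identifications commute with $F^*$.

For each puncture $s$, choose a point of $X'_{\bar k}$ above it, with stabilizer $G_s$. The local monodromy at $s$ is the pullback along $Z_s=S_{\bar k}/G_s\to Z_{\bar k}$. So $\mathcal P$ corresponds to the irreducible periodic points of $M_r$ whose semisimplified pullbacks to the $Z_s$ are prescribed.

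By Lemma 4.3, these conditions can be tested on curves $C_s\subset Z_s$. After a finite extension of scalars, they define a fibre of $\Sigma\to\prod_sX_{C_s}$. By Proposition 5.4, this fibre is Zariski closed in $M_r$.

Let $Y$ be the Zariski closure of $\mathcal P$ in this fibre. It is $V$-stable because $\mathcal P$ is, and its irreducible periodic points are exactly $\mathcal P$. Apply Theorem C to $Y$ and to $Y\cap M_r^{\rm dec}$, and subtract. Fatou's lemma applies as before. ∎

## References

[Ab] T. Abe, *Langlands correspondence for isocrystals and the existence of crystalline companions for curves*, J. Amer. Math. Soc. 31 (2018).

[AE] T. Abe, H. Esnault, *A Lefschetz theorem for overconvergent isocrystals with Frobenius structure*, Ann. Sci. ENS 52 (2019).

[Al] J. Alper, *Adequate moduli spaces and geometrically reductive group schemes*, Algebr. Geom. 1 (2014).

[Ar] M. Artin, *On the solutions of analytic equations*, Invent. Math. 5 (1968).

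[Be] V. Berkovich, *Finiteness theorems for vanishing cycles of formal schemes*, Israel J. Math. 210 (2015).

[Bh] B. Bhatt, *Crystals and Chern classes*, arXiv:2310.00676.

[BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Formal and rigid geometry IV*, Invent. Math. 119 (1995).

[De] P. Deligne, *Comptage de faisceaux ℓ-adiques*, Astérisque 369 (2015).

[Dr] V. Drinfeld, *The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field*, Funct. Anal. Appl. 15 (1981).

[ES] H. Esnault, A. Shiho, *Convergent isocrystals on simply connected varieties*, Ann. Inst. Fourier 68 (2018).

[Ha] J. Hall, *Openness of versality via coherent functors*, J. reine angew. Math. 722 (2017).

[H1] R. Huber, *Continuous valuations*, Math. Z. 212 (1993).

[H2] R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, Vieweg, 1996.

[HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge, 2010.

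[Il] L. Illusie, *Complexe cotangent et déformations I*, Lecture Notes in Math. 239.

[Ka] E. Katsigianni, *Moduli of rank 1 isocrystals*, arXiv:1810.11845.

[K1] K. Kedlaya, *Fourier transforms and p-adic "Weil II"*, Compos. Math. 142 (2006).

[K2] K. Kedlaya, *Étale and crystalline companions* I, Épijournal Géom. Algébrique 6 (2022); II, arXiv:2008.13053.

[L1] A. Langer, *Semistable sheaves in positive characteristic*, Ann. of Math. 159 (2004).

[L2] A. Langer, *Semistable modules over Lie algebroids in positive characteristic*, Doc. Math. 19 (2014).

[OS] G. Oh, K. Shimizu, *Moduli stacks of crystals and isocrystals*, arXiv:2504.14801.

[Po] B. Poonen, *Bertini theorems over finite fields*, Ann. of Math. 160 (2004).

[S1, S2] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety* I, II, Publ. Math. IHÉS 79, 80 (1994).

[St] *The Stacks Project*.

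[Va] Y. Varshavsky, *Local terms for transversal intersections*, Compos. Math. 159 (2023).

[Vo] V. Voevodsky, *Homology of schemes*, Selecta Math. 2 (1996).

[Y1] H. Yu, *Comptage des systèmes locaux ℓ-adiques sur une courbe*, Ann. of Math. 197 (2023).

[Y2] H. Yu, *Rank 2 ℓ-adic local systems and Higgs bundles over a curve*, arXiv:2301.13157.
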